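\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Rp}{\R_{>0}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Finite extensions and retracts of CAT(0) groups]{Finite extensions and retracts of CAT(0) groups need not be CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite aspherical $2$-complex which has a non-positively curved double cover, but whose fundamental group is not CAT(0). Thus being CAT(0) is not a commensurability invariant. There are closed manifolds with the same property in every dimension $n\ge 4$. We also show that a retract of a CAT(0) group need not be virtually CAT(0).

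These results come from a multiplicative relation between translation lengths, which holds whenever a direct square of a free group has quasi-convex factors and a quasi-convex diagonal. The same relation shows that ratios of translation lengths in the geometric CAT(0) actions of a group can fill an arbitrary rational semialgebraic subset of the positive orthant, and that Nielsen realization for CAT(0) groups fails for every non-trivial finite group.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

A group is called \emph{CAT(0)} if it acts \emph{geometrically}, that is, properly and cocompactly by isometries, on a proper CAT(0) space. The basic examples are the fundamental groups of compact non-positively curved spaces. Such an action has strong algebraic consequences: the group is finitely presented, its conjugacy problem is solvable, and its solvable subgroups are virtually abelian \cite{BH}. A subgroup of finite index in a CAT(0) group is CAT(0), because it acts geometrically on the same space.

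In this paper we give negative answers to the following two questions:
\begin{itemize}
\item if a group has a CAT(0) subgroup of finite index, is it CAT(0)?
\item is every retract of a CAT(0) group CAT(0)?
\end{itemize}
The first is a long-standing folklore problem. As far as we know, both were open.

Our starting point is the work of Antol\'in, Minasyan and Sisto \cite{AMS} on the class $\mathcal{AVR}$. It consists of the groups obtained from a finitely generated right angled Artin group by passing to a subgroup of finite index, then to a retract, and then to an overgroup of finite index. They prove that residual finiteness of the outer automorphism group survives these operations. Right angled Artin groups are CAT(0), and one would like to know whether the last two operations preserve the geometry as well.

For finite extensions this is again a question about outer automorphisms. If $H$ has trivial center then every finite subgroup $Q\leqslant Out(H)$ determines an extension of $H$ by $Q$. This extension is CAT(0) exactly when $Q$ can be realized by symmetries of some geometric CAT(0) action of $H$. So the first question contains the Nielsen realization problem for CAT(0) groups. Realization is possible for surface groups by Kerckhoff's theorem \cite{Ker}, and for free groups (see \cite{Cul}). Kapovich and Leeb \cite{KaL} showed that a graph manifold is non-positively curved as soon as one of its finite covers is.

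Some more restrictive properties are known to be lost in finite extensions. The $(3,3,3)$ triangle group is virtually $\Z^2$, but it is neither cocompactly cubulated \cite{Hag} nor hierarchically hyperbolic \cite{PS}. The earlier result closest to ours is due to Bridson \cite{Bri}, who proved that the least dimension of a CAT(0) space on which a group acts properly by semisimple isometries can drop in a subgroup of finite index. Our first theorem says that sometimes no dimension is large enough for a geometric action.

\begin{thm}\label{thm:ext}
There is a finite aspherical $2$-complex $K$ such that
\begin{itemize}
\item[(a)] some connected double cover of $K$ has a piecewise Euclidean metric of non-positive curvature;
\item[(b)] the group $G=\pi_1(K)$ is not CAT(0).
\end{itemize}
\end{thm}

The group $G$ has nine generators and eleven defining relations; see \eqref{eq:M} and \eqref{eq:G}. We prove more than (b): the group $G$ has no proper cobounded action on a metric space with an invariant conical bicombing (Definition \ref{def:conical}). This also excludes Busemann spaces and injective metric spaces.

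The same phenomenon occurs for manifolds.

\begin{thm}\label{thm:man}
For every $n\ge 4$ there is a closed aspherical $n$-manifold whose fundamental group is not CAT(0), and which has a double cover with a piecewise Euclidean metric of non-positive curvature.
\end{thm}

For retracts the failure persists in all subgroups of finite index.

\begin{thm}\label{thm:retr}
There is a CAT(0) group with a retract that has no CAT(0) subgroup of finite index.
\end{thm}

Behind Theorem \ref{thm:ext} lies the fact that the geometric CAT(0) actions of a group cannot be averaged. They do not form anything like Teichm\"uller space: the next result shows that they obey a universality theorem in the spirit of Mn\"ev \cite{Mnev}. We write $\ell(g)$ for the translation length of $g$. A set is \emph{semialgebraic over $\Q$} if it is a finite union of sets defined by finitely many polynomial equations and strict inequalities with rational coefficients.

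\begin{thm}\label{thm:univ}
Let $S\subseteq\Rp^n$ be semialgebraic over $\Q$. Then there are a finite aspherical $2$-complex $K$ and elements $g_0,\dots,g_n\in\pi_1(K)$ such that $S$ is exactly the set of vectors
$$\left(\frac{\ell(g_1)}{\ell(g_0)},\dots,\frac{\ell(g_n)}{\ell(g_0)}\right)$$
arising from geometric actions of $\pi_1(K)$ on CAT(0) spaces. Every point of $S$ comes from a non-positively curved piecewise Euclidean metric on $K$.
\end{thm}

For example, the space of length functions of the geometric CAT(0) actions of a group can be disconnected. Also, any positive real algebraic number can be forced to be a ratio of two translation lengths. An equivariant version of the construction determines which patterns of CAT(0) subgroups can occur in a finite extension: there are no restrictions apart from the obvious ones.

\begin{thm}\label{thm:fam}
Let $Q$ be a finite group and let $\cF$ be a family of subgroups of $Q$ closed under conjugation and under taking subgroups. Then there are a finite aspherical $2$-complex $K$ and an epimorphism $\pi\colon\pi_1(K)\to Q$ such that, for every $P\leqslant Q$, the group $\pi^{-1}(P)$ is CAT(0) if and only if $P\in\cF$.
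\end{thm}

\begin{cor}\label{cor:Nielsen}
Every finite group $Q$ embeds in $Out(H)$, for some torsion-free CAT(0) group $H$, in such a way that no non-trivial element of $Q$ preserves the length function of any geometric CAT(0) action of $H$.
\end{cor}

We do not decide whether all groups in $\mathcal{AVR}$ are CAT(0).

\subsection{Details of the proof}
The usual way of showing that a group is not CAT(0) goes back to Gersten \cite{Ger}. The Flat Torus Theorem imposes linear relations on the squares of translation lengths, and one shows that these have no positive solution. This cannot work for Theorem \ref{thm:ext}. If a subgroup of index $2$ acts geometrically on $X$, then the whole group acts properly by semisimple isometries on $X\times X$, so all such relations can be satisfied. An obstruction has to use cocompactness.

We use it through the known fact that centralizers are quasi-convex. Let $F$ be a free group. By an amalgamation one can make the diagonal of $F\times F$ a centralizer. Our main technical result (Theorem \ref{thm:diag}) then says that the diagonal has constant slope:
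$$\frac{\ell(x,1)}{\ell(1,x)}=\frac{\ell(y,1)}{\ell(1,y)}\qquad\text{for all non-commuting }x,y\in F.$$
The slope itself is arbitrary, so we get a relation $ad=bc$ between four otherwise unconstrained lengths. Its solution set is not convex. For instance, the equations $ad=1$ and $a^2+d^2=9$ are symmetric in $a$ and $d$ and have positive solutions, but none with $a=d$. Theorem \ref{thm:ext} is obtained by building these two equations into a $2$-complex.

Theorem \ref{thm:diag} is proved in Sections \ref{sec:lines} and \ref{sec:diag}, and the building block is described in Section \ref{sec:mult}. Section \ref{sec:ext} contains the proofs of Theorems \ref{thm:ext} and \ref{thm:retr}. Theorems \ref{thm:univ} and \ref{thm:fam} are proved in Section \ref{sec:univ}, and Theorem \ref{thm:man} in Section \ref{sec:man}.

Several ideas are borrowed. Theorem \ref{thm:diag} is a relative of the rigidity of convex cocompact groups in higher rank, due to Kleiner and Leeb \cite{KlL} and to Quint \cite{Qui}. Its proof begins with a coarse form of the flat strip argument (compare \cite{BH,DL2}). Encoding polynomial equations by blocks for addition and multiplication is the method of Mn\"ev \cite{Mnev}, which Kapovich and Millson \cite{KM} applied to representation varieties. In Section \ref{sec:man} we use Gromov's hyperbolization by products with an interval (see \cite{DJ}), in a relative form of the kind introduced by Hu \cite{Hu}.

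\section{Preliminaries}

\subsection{Notation}
We write $C_G(W)$ for the centralizer of $W$ in $G$. All actions on metric spaces are by isometries.

Let $G$ act on $(X,\d)$ and fix $o\in X$. The action is \emph{proper} if $\{g\in G\mid \d(o,go)\le r\}$ is finite for every $r$. It is \emph{cobounded} if $X$ lies in a bounded neighborhood of $Go$. The \emph{length function} of the action is
$$\ell(g)=\lim_{n\to\infty}\frac{\d(o,g^no)}{n}.$$
It is invariant under conjugation, it satisfies $\ell(g^n)=|n|\ell(g)$, and $\ell(gh)\le\ell(g)+\ell(h)$ whenever $g$ and $h$ commute. For a geometric action on a CAT(0) space it is the usual translation length, and it is positive on elements of infinite order.

If only a subgroup $H$ of finite index in $G$ acts on $X$, we extend $\ell$ to $G$ by setting $\ell(g)=\ell(g^m)/m$ for any $m\ge1$ with $g^m\in H$. The extension is invariant under conjugation by $H$.

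\subsection{Conical actions}
We work with the following weak form of non-positive curvature, studied by Descombes and Lang \cite{DL1}.

\begin{defn}\label{def:conical}
A \emph{conical bicombing} on a metric space $X$ is a map $\sigma\colon X\times X\times[0,1]\to X$ such that each $\sigma(p,q,\cdot)$ is a constant speed geodesic from $p$ to $q$, and
\begin{equation}\label{eq:conical}
\d\big(\sigma(p,q,\lambda),\sigma(p',q',\lambda)\big)\le(1-\lambda)\d(p,p')+\lambda\d(q,q')
\end{equation}
for all $p,q,p',q'\in X$ and $\lambda\in[0,1]$. We call an action of $G$ on $X$ \emph{conical} if it is proper and cobounded, and $X$ is equipped with a conical bicombing satisfying $g\sigma(p,q,\lambda)=\sigma(gp,gq,\lambda)$ for all $g\in G$.
\end{defn}

Geometric actions on CAT(0) spaces are conical, since the metric is convex \cite[II.2.2]{BH}. The same holds for proper cobounded actions on Busemann spaces and, by \cite[Prop.~3.8]{Lang}, on injective metric spaces.

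Given a conical action, call a subgroup $Z\leqslant G$ \emph{quasi-convex} if there is $\e\ge0$ such that for all $g,g'\in Z$ the geodesic $\sigma(go,g'o,\cdot)$ stays within distance $\e$ of $Zo$. A subgroup of finite index in a quasi-convex subgroup is quasi-convex, because the two orbits are at finite Hausdorff distance. The next lemma is standard (see \cite{AB,Rua}).

\begin{lem}\label{lem:centr-qc}
In a conical action of $G$, the centralizer of a finitely generated subgroup is quasi-convex.
\end{lem}

\begin{proof}
Let $Z=C_G(\gen{z_1,\dots,z_k})$ and $D=\max_i\d(o,z_io)$. Choose $r$ so that every point of $X$ is within $r$ of $Go$. Let $p=\sigma(go,g'o,\lambda)$ with $g,g'\in Z$. Each $z_i$ moves $go$ and $g'o$ by at most $D$, so $\d(p,z_ip)\le D$ by \eqref{eq:conical}. Take $h\in G$ with $\d(ho,p)\le r$. Then each $h^{-1}z_ih$ moves $o$ by at most $D+2r$.

By properness, only finitely many tuples $(h^{-1}z_ih)_{i}$, $h\in G$, have this property. Fix elements $h_1,\dots,h_m$ producing all of them. Then $hh_j^{-1}\in Z$ for some $j$, and $\d(hh_j^{-1}o,p)\le r+\max_j\d(o,h_jo)$.
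\end{proof}

\subsection{Graphs of spaces}
The total space of a finite graph of spaces is obtained from the disjoint union of the vertex spaces by attaching, for each edge space $Y$, a \emph{tube} $Y\times I$ along its two ends; here $I$ is a compact interval. Suppose that the attaching maps are $\pi_1$-injective. Then the fundamental group of the total space is that of the corresponding graph of groups. If moreover all vertex and edge spaces are aspherical, then so is the total space \cite{SW}.

A space is \emph{non-positively curved} if it is locally CAT(0). The fundamental group of a compact connected non-positively curved complex acts geometrically on the universal cover, which is CAT(0). If $g$ is represented by a closed local geodesic then $\ell(g)$ is its length. A local isometry between such complexes is $\pi_1$-injective \cite[II.4.14]{BH}.

\begin{lem}[{see \cite[II.11.6, II.11.13]{BH}}]\label{lem:glue}
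Consider a finite graph of compact non-positively curved complexes in which all attaching maps are local isometries. Give the tubes the product metrics. Then the total space is non-positively curved, and the vertex spaces are locally convex in it.
\end{lem}

\begin{lem}\label{lem:centr-tree}
Let $G$ be the fundamental group of a graph of groups and let $A$ be a vertex group. If a subgroup $W\leqslant A$ is not conjugate in $A$ into any incident edge group, then $C_G(W)\leqslant A$.
\end{lem}

\begin{proof}
In the Bass--Serre tree, $W$ fixes the vertex stabilized by $A$ and no edge at this vertex. So it fixes no other vertex. The centralizer preserves the fixed set of $W$.
\end{proof}

\section{Straight lines in quasi-convex free subgroups}\label{sec:lines}

In this section and the next we fix a conical action of a group $G$ on $(X,\d)$, with bicombing $\sigma$ and base point $o$.

\begin{defn}
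A map $\gamma\colon\R\to X$ is \emph{$C$-straight} if for all $s\le s'$ and $\lambda\in[0,1]$
\begin{itemize}
\item[(S1)] $\big|\d(\gamma(s),\gamma(s'))-(s'-s)\big|\le C$;
\item[(S2)] $\d\big(\sigma(\gamma(s),\gamma(s'),\lambda),\,\gamma((1-\lambda)s+\lambda s')\big)\le C$.
\end{itemize}
\end{defn}

If $\gamma$ is $C$-straight then so is $s\mapsto g\gamma(s+\delta)$, for all $g\in G$ and $\delta\in\R$.

\begin{lem}\label{lem:parallel}
Let $\gamma$ and $\gamma'$ be $C$-straight and suppose that $f(s)=\d(\gamma(s),\gamma'(s))$ is bounded. Then $|f(s)-f(s')|\le2C$ for all $s,s'\in\R$.
\end{lem}

\begin{proof}
By (S2) and \eqref{eq:conical}, for $s_0\le s_1$ and $\lambda\in[0,1]$ we have
$$f((1-\lambda)s_0+\lambda s_1)\le(1-\lambda)f(s_0)+\lambda f(s_1)+2C.$$
Let $s<s'$. Write $s'$ as a convex combination of $s_0=s$ and $s_1$, and let $s_1\to+\infty$. Then $\lambda\to0$, and since $f$ is bounded we get $f(s')\le f(s)+2C$. Similarly, writing $s$ as a convex combination of $s_0\to-\infty$ and $s_1=s'$ gives $f(s)\le f(s')+2C$.
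\end{proof}

For $x,y\in G$ with $\ell(x),\ell(y)>0$ define $L_{x,y}\colon\R\to G$ by
$$L_{x,y}(s)=\begin{cases}x^{\lfloor s/\ell(x)\rfloor}&\text{if }s<0,\\ y^{\lfloor s/\ell(y)\rfloor}&\text{if }s\ge0.\end{cases}$$

\begin{lem}\label{lem:lines}
Let $F\leqslant G$ be a finitely generated free quasi-convex subgroup, and suppose that $x,y\in F$ do not commute. Then $\ell(x),\ell(y)>0$, and the map $\gamma(s)=L_{x,y}(s)o$ is $C$-straight for some $C$.
\end{lem}

\begin{proof}
Let $T$ be a Cayley tree of $F$, let $\e$ be a quasi-convexity constant, and let $g,g'\in F$. Cut the geodesic $\sigma(go,g'o,\cdot)$ into $m\le\d(go,g'o)+1$ pieces of length at most $1$. Choose $g=g_0,g_1,\dots,g_m=g'$ in $F$ so that $g_io$ is within $\e$ of the $i$-th subdivision point. Then $\d(g_io,g_{i+1}o)\le2\e+1$. By properness $\d_T(g_i,g_{i+1})\le\kappa$ for a constant $\kappa$ independent of $g$ and $g'$.

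This has two consequences. First, $\d_T(g,g')\le\kappa(\d(go,g'o)+1)$, so $\ell$ is positive on $F\setminus\{1\}$. Second, since $T$ is a tree, every vertex of the segment $[g,g']\subseteq T$ is within $\kappa$ of some $g_i$.

Put $w_n=x^n$ for $n<0$ and $w_n=y^n$ for $n\ge0$. As $x$ and $y$ do not commute, the ends $x^{-\infty}$ and $y^{+\infty}$ of $T$ are distinct, so $(w_n)$ is a quasi-geodesic in $T$. Hence $w_j$ is uniformly close to $[w_i,w_k]$ whenever $i\le j\le k$. The orbit map is Lipschitz, so there is $C_1$ such that
\begin{equation}\label{eq:pass}
\sigma(w_io,w_ko,\cdot)\text{ passes within $C_1$ of $w_jo$ whenever } i\le j\le k.
\end{equation}
For such indices it follows that
\begin{equation}\label{eq:add}
0\le\d(w_io,w_jo)+\d(w_jo,w_ko)-\d(w_io,w_ko)\le2C_1.
\end{equation}
Thus $n\mapsto\d(o,y^no)$ is subadditive on $\N$, and becomes superadditive after subtracting $2C_1$. Therefore $n\ell(y)\le\d(o,y^no)\le n\ell(y)+2C_1$ for $n\ge0$, and the same holds for $x$. Together with \eqref{eq:add} for $j=0$, this gives (S1) with some constant $C_2$.

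Now let $s\le s'$ and $s''=(1-\lambda)s+\lambda s'$. By \eqref{eq:pass} some point $q$ of the geodesic $\sigma(\gamma(s),\gamma(s'),\cdot)$ is within $C_1$ of $\gamma(s'')$. Its distance from $\gamma(s)$ differs from $\lambda(s'-s)$ by at most $C_1+C_2$. The distance from $\gamma(s)$ to $\sigma(\gamma(s),\gamma(s'),\lambda)$ differs from $\lambda(s'-s)$ by at most $C_2$. Both points lie on one geodesic issuing from $\gamma(s)$, so they are at most $C_1+2C_2$ apart. This proves (S2) with $C=2C_1+2C_2$.
\end{proof}

\section{Quasi-convex diagonals}\label{sec:diag}

We can now prove the main technical result.

\begin{thm}\label{thm:diag}
Let $G$ be a group with a conical action, and let $F\times F$ be a subgroup of $G$, where $F$ is a finitely generated free group. Suppose that $F\times1$, $1\times F$ and $\Delta=\{(f,f)\mid f\in F\}$ are quasi-convex. Then for all non-commuting $x,y\in F$
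$$\ell(x,1)\,\ell(1,y)=\ell(1,x)\,\ell(y,1)>0.$$
\end{thm}

\begin{proof}
Put
$$a=\ell(x,1),\quad b=\ell(1,x),\quad c=\ell(y,1),\quad d=\ell(1,y),\quad\alpha=\ell(x,x),\quad\beta=\ell(y,y).$$
These numbers are positive by Lemma \ref{lem:lines}. By the same lemma there is $C$ such that each of
$$L_1=L_{(x,1),(y,1)},\quad L_1'=L_{(x,1),(y^{-1},1)},\quad L_2=L_{(1,x),(1,y)},\quad L_3=L_{(x,x),(y,y)}$$
gives a $C$-straight map when applied to $o$. The values of $L_1$ and $L_1'$ commute with those of $L_2$. Define
$$p\colon\R^2\to X,\quad p(s,t)=L_1(s)L_2(t)o,\qquad\text{and}\qquad D(v)=\d(o,p(v))\ \text{ for }v\in\R^2.$$
Note that $p(0)=o$. We split the argument into three claims.

\smallskip
{\bf Claim 1:} $|\d(p(u),p(u+v))-D(v)|\le4C$ for all $u,v\in\R^2$.

Let $v=(\delta,\tau)$. By (S1) for $L_1$ and $L_2$,
\begin{equation}\label{eq:upper}
\d(p(s,t),p(s+\delta,t+\tau))\le|\delta|+|\tau|+2C\qquad\text{for all }s,t.
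\end{equation}
For fixed $t$, the maps $s\mapsto p(s,t)$ and $s\mapsto p(s+\delta,t+\tau)$ are $C$-straight. So by Lemma \ref{lem:parallel}, replacing $s$ with $0$ changes the left side of \eqref{eq:upper} by at most $2C$. In the same way, replacing $t$ with $0$ changes it by at most $2C$. This proves Claim 1.

\smallskip
It follows that $D(v+v')\le D(v)+D(v')+4C$ and $|D(-v)-D(v)|\le4C$. Hence the limit
$$\|v\|=\lim_{n\to\infty}D(nv)/n$$
exists, and defines an even subadditive function which is homogeneous for positive rational scalars. By \eqref{eq:upper} we have $\|(\delta,\tau)\|\le|\delta|+|\tau|$, so this function is continuous and is a seminorm. By (S1), $\|(1,0)\|=\|(0,1)\|=1$.

\smallskip
{\bf Claim 2:} $\|\cdot\|$ is a norm.

Define $p'$, $D'$ and $\|\cdot\|'$ in the same way, using $L_1'$ in place of $L_1$. Claim 1 holds for them too. The maps $p$ and $p'$ agree on the half-plane $s\le0$, and for every $v$ there is $u$ such that $u$ and $u+v$ lie in this half-plane. Thus $|D-D'|\le8C$, and $\|\cdot\|'=\|\cdot\|$. On the other hand, for $n\in\N$ and $t\in\R$,
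$$D'(nc,nt)=\d\big(o,(y^{-n},1)L_2(nt)o\big)=\d\big(p(nc,0),p(0,nt)\big),$$
which is within $4C$ of $D(-nc,nt)$. Therefore $\|(c,t)\|=\|(-c,t)\|$. By homogeneity, $\|(s,t)\|=\|(-s,t)\|=\|(s,-t)\|$ for all $s,t$. The triangle inequality now gives $\|(s,t)\|\ge\max\{|s|,|t|\}$, proving Claim 2.

\smallskip
{\bf Claim 3:} The vectors $v_-=(a,b)/\alpha$ and $v_+=(c,d)/\beta$ are equal.

By the definitions, $L_3(-n)o=p(-nv_-)$ and $L_3(n)o=p(nv_+)$ for $n\ge1$. By (S2) for $L_3$, the point $o$ is within $C$ of $\sigma(p(-nv_-),p(nv_+),\frac12)$. Take $w\in\R^2$ and compare this geodesic with the constant geodesic at $p(nw)$, using \eqref{eq:conical}:
$$\d(o,p(nw))\le C+\tfrac12\d(p(-nv_-),p(nw))+\tfrac12\d(p(nv_+),p(nw)).$$
Divide by $n$ and apply Claim 1. With $e=(v_--v_+)/2$ and $f=(v_-+v_+)/2$ we obtain
$$\|w\|\le\tfrac12\|w+e+f\|+\tfrac12\|w+e-f\|\qquad\text{for all }w\in\R^2.$$
Iterating $n$ times gives $\|w\|\le\mathbb E\,\|w+ne+S_nf\|$, where $S_n$ is a sum of $n$ independent uniform random signs. For $w=-ne$ this reads
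$$n\|e\|\le\|f\|\;\mathbb E|S_n|\le\|f\|\sqrt n.$$
Hence $\|e\|=0$, and $e=0$ by Claim 2.

\smallskip
By Claim 3 the vectors $(a,b)$ and $(c,d)$ are proportional, that is, $ad=bc$.
\end{proof}

\section{Multipliers}\label{sec:mult}

From now on $R$ denotes the rose with two petals $x$ and $y$, and $F=\pi_1(R)=\gen{x,y}$. Let $\cM$ be the graph of spaces with two vertex spaces, both equal to $R\times R$, and one edge space $R$. The tube is attached to the first vertex space by the diagonal map, and to the second by the inclusion of the first factor. Then $\cM$ is a finite aspherical $2$-complex.

Write $x_1=(x,1)$, $y_1=(y,1)$, $x_2=(1,x)$, $y_2=(1,y)$ for the generators of the first vertex group, and $z_1,z_2$ for the generators of the second factor of the second vertex group. The fundamental group of $\cM$ is
\begin{equation}\label{eq:M}
M=\left\langle x_1,y_1,x_2,y_2,z_1,z_2\ \middle|\
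\begin{array}{l}
[x_1,x_2],\ [x_1,y_2],\ [y_1,x_2],\ [y_1,y_2],\\
{[z_i,x_1x_2]},\ [z_i,y_1y_2]\quad(i=1,2)
\end{array}\right\rangle.
\end{equation}
Put $F_1=\gen{x_1,y_1}$, $F_2=\gen{x_2,y_2}$, $\Delta=\gen{x_1x_2,y_1y_2}$ and $Z=\gen{z_1,z_2}$. Thus $M=(F_1\times F_2)*_\Delta(\Delta\times Z)$.

\begin{defn}
A copy of $M$ in a group $G$ is a \emph{multiplier} if
$$C_G(F_1')=F_2,\qquad C_G(F_2')=F_1,\qquad C_G(Z')=\Delta$$
for all subgroups $F_1'\leqslant F_1$, $F_2'\leqslant F_2$ and $Z'\leqslant Z$ of finite index.
\end{defn}

\begin{lem}\label{lem:is-mult}
Suppose that a graph of groups contains the edge $(F_1\times F_2)*_\Delta(\Delta\times Z)$, and that all other edges at its two endpoints have cyclic edge groups. Then this copy of $M$ is a multiplier in the fundamental group $G$.
\end{lem}

\begin{proof}
The groups $F_1'$, $F_2'$ and $Z'$ are not cyclic. The first two meet every conjugate of $\Delta$ in $F_1\times F_2$ trivially, and $Z'$ meets the normal subgroup $\Delta\lhd\Delta\times Z$ trivially. By Lemma \ref{lem:centr-tree} their centralizers can be computed inside the vertex groups. It remains to recall that a non-abelian subgroup of a free group has trivial centralizer.
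\end{proof}

The next two statements justify the name.

\begin{prop}\label{prop:mult}
Let $M$ be a multiplier in $G$, and let $H\leqslant G$ be a subgroup of finite index with a conical action. Then
$$\ell(x_1)\,\ell(y_2)=\ell(x_2)\,\ell(y_1)>0.$$
\end{prop}

\begin{proof}
The subgroup $F'=\{f\in F\mid(f,1),(1,f)\in H\}$ has finite index in $F$, and $F'\times F'\leqslant H$. The two factors and the diagonal of $F'\times F'$ have finite index in $C_H(1\times F')$, $C_H(F'\times1)$ and $C_H(Z\cap H)$, respectively. By Lemma \ref{lem:centr-qc} they are quasi-convex in $H$. Choose $m\ge1$ with $x^m,y^m\in F'$, and apply Theorem \ref{thm:diag} to these two elements.
\end{proof}

\begin{lem}\label{lem:metric}
Let $a,b,c,d>0$ satisfy $ad=bc$. Then the vertex and edge spaces of $\cM$ can be given non-positively curved metrics for which the attaching maps are local isometries, and for which $x_1$, $x_2$, $y_1$, $y_2$ and $x_1y_2$ are represented in the first vertex space by closed local geodesics of lengths $a$, $b$, $c$, $d$ and $\sqrt{a^2+d^2}$.
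\end{lem}

\begin{proof}
Let $R(a,c)$ be the rose whose petals $x$ and $y$ have lengths $a$ and $c$. Give the first vertex space the product metric $R(a,c)\times R(b,d)$. The second factor is the first one rescaled by $\mu=b/a=d/c$. So the lift of the diagonal map to universal covers multiplies all distances by $\nu=\sqrt{1+\mu^2}$. Hence the diagonal map is a local isometry from $R(\nu a,\nu c)$. Take this rose as the edge space, and take $R(\nu a,\nu c)\times R(1,1)$ as the second vertex space. The element $x_1y_2$ is represented by the diagonal of a locally convex rectangular torus with sides $a$ and $d$.
\end{proof}

\section{Finite extensions and retracts}\label{sec:ext}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Let $K$ be obtained from $\cM$ by attaching three cylinders to the first vertex space, so that its fundamental group is
\begin{equation}\label{eq:G}
G=\big\langle M,r,s,t\ \big|\ rx_2r^{-1}=y_1,\quad s(x_1y_2)s^{-1}=y_1^3,\quad tx_1t^{-1}=y_2\big\rangle.
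\end{equation}
We attach the ends of the cylinders at constant speed along petals and along the diagonal of the torus $x\times y$. The complex $K$ is finite, $2$-dimensional and aspherical. By Lemma \ref{lem:is-mult}, $M$ is a multiplier in $G$.

(a) Let $\wt K$ be the double cover given by the homomorphism $G\to\Z/2\Z$ which is non-trivial on $t$ and trivial on the other generators. It consists of two copies of $\cM$, each with its own $r$-cylinder and $s$-cylinder, and two $t$-cylinders. Each $t$-cylinder joins the loop $x_1$ in one copy to the loop $y_2$ in the other.

Choose $\theta>0$ with $\theta^2+\theta^{-2}=9$. Apply Lemma \ref{lem:metric} to the two copies of $\cM$ with
$$(a,b,c,d)=(\theta,1,1,\theta^{-1})\qquad\text{and}\qquad(a,b,c,d)=(\theta^{-1},1,1,\theta).$$
Both ends of an $r$-cylinder have length $1$, and both ends of an $s$-cylinder have length $3$. One $t$-cylinder has both ends of length $\theta$, and the other has both ends of length $\theta^{-1}$. By Lemma \ref{lem:glue}, $\wt K$ is non-positively curved.

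(b) Suppose that $G$ has a conical action. The relations \eqref{eq:G} give $\ell(x_2)=\ell(y_1)$ and $\ell(x_1)=\ell(y_2)$. By Proposition \ref{prop:mult}, $\ell(x_1)^2=\ell(y_1)^2>0$. Since $x_1$ and $y_2$ commute,
$$3\ell(y_1)=\ell(x_1y_2)\le\ell(x_1)+\ell(y_2)=2\ell(y_1),$$
a contradiction. So $G$ has no conical action, and in particular it is not CAT(0).
\end{proof}

\begin{rem}\label{rem:overgroup}
The proof of (b) applies without change to any group that contains $G$ and in which $M$ is still a multiplier.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:retr}]
Consider the group
$$G_0=\big\langle M,r,s,t\ \big|\ rx_1r^{-1}=x_2,\quad sx_1s^{-1}=y_1,\quad tx_1^2t^{-1}=y_2\big\rangle.$$
By Lemma \ref{lem:is-mult}, $M$ is a multiplier in $G_0$.

Suppose that a subgroup $H\leqslant G_0$ of finite index $m$ has a conical action. We may assume that $H$ is normal. For $h\in G_0$, the function $\ell_h(g)=\ell(hgh^{-1})$ on $G_0$ depends only on the coset $Hh$. It is the length function of another conical action of $H$, so it satisfies the conclusion of Proposition \ref{prop:mult}. Let $\Lambda$ be the product of the $m$ functions $\ell_h$. Then $\Lambda$ is invariant under conjugation in $G_0$, and
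$$\Lambda(g^2)=2^m\Lambda(g),\qquad\Lambda(x_1)\Lambda(y_2)=\Lambda(x_2)\Lambda(y_1)>0.$$
The defining relations turn the last equation into $2^m\Lambda(x_1)^2=\Lambda(x_1)^2>0$, which is absurd. So $G_0$ has no CAT(0) subgroup of finite index.

It remains to exhibit $G_0$ as a retract of a CAT(0) group. For a group $P$ let $M(P)=(P\times P)*_P(P\times Z)$, where $P$ is embedded as the diagonal on the left and as the first factor on the right. This construction is functorial in $P$, and $M(F)=M$. Take $P=F\times F$. The diagonal map $F\to P$ and the first projection $P\to F$ induce homomorphisms $M\to M(P)\to M$ whose composition is the identity. Denote the first one by $g\mapsto\hat g$, and put
$$\widehat G_0=\big\langle M(P),r,s,t\ \big|\ r\hat x_1r^{-1}=\hat x_2,\quad s\hat x_1s^{-1}=\hat y_1,\quad t\hat x_1^2t^{-1}=\hat y_2\big\rangle.$$
Both homomorphisms extend by the identity on $r,s,t$. Hence $G_0$ is a retract of $\widehat G_0$.

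Realize $P\times P$ as the fundamental group of $(R_1\times R_2)\times(R_3\times R_4)$, where the roses have the following \emph{squared} petal lengths:
$$\begin{array}{c|cccc}
&R_1&R_2&R_3&R_4\\\hline
x&14&2&7&9\\
y&2&14&1&63
\end{array}$$
The rose $R_3$ is a rescaling of $R_1$, and $R_4$ is a rescaling of $R_2$. As in Lemma \ref{lem:metric}, the diagonals of $R_1\times R_3$ and $R_2\times R_4$ are locally isometrically embedded roses. Their product $Y$ represents the diagonal of $P\times P$. Join it by a tube $Y\times I$ to the first factor of $Y\times R(1,1)$. The resulting space has fundamental group $M(P)$.

The elements $\hat x_1$, $\hat y_1$, $\hat x_2$, $\hat y_2$ are represented by diagonals of rectangular tori in the first vertex space. Their squared lengths are $14+2$, $2+14$, $7+9$ and $1+63$, so their lengths are $4$, $4$, $4$ and $8$. Thus the three cylinders corresponding to $r$, $s$, $t$ can be attached by local isometries. By Lemma \ref{lem:glue}, $\widehat G_0$ is CAT(0).
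\end{proof}

\section{Length functions of CAT(0) groups}\label{sec:univ}

\subsection{Complexes associated with systems of equations}
A \emph{system} $\Sigma$ consists of a finite set $V$ of variables and a finite indexed family of equations, each of one of the forms
$$u+v=w\qquad\text{or}\qquad v_1v_4=v_2v_3.$$
A variable may occur several times in an equation. By a \emph{solution} we always mean a positive solution $U\colon V\to\Rp$. The equations are homogeneous, so solutions can be rescaled. We call $\Sigma$ \emph{connected} if the incidence graph of variables and equations is connected.

\begin{lem}\label{lem:encode}
Let $S\subseteq\Rp^n$ be semialgebraic over $\Q$. There is a connected system with distinct variables $e,u_1,\dots,u_n$, among others, such that $S$ is the set of vectors $(U(u_i)/U(e))_{i=1}^n$, where $U$ ranges over all solutions.
\end{lem}

\begin{proof}
An inequality $g>0$ holds if and only if $\xi^2g=1$ for some $\xi\in\R$. Conjunctions and disjunctions of equations can be expressed by sums of squares and by products. Every real number is a difference of two positive numbers. Hence there is a polynomial $f$ with integer coefficients such that
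$$S=\{u\in\Rp^n\mid f(u,\xi)=0\text{ for some }\xi\in\Rp^k\}.$$
Write $f=f_+-f_-$, where $f_\pm$ are non-zero polynomials with non-negative integer coefficients. Each of them can be computed from $1$, the $u_i$ and the $\xi_j$ by finitely many additions and multiplications, and all intermediate values are positive.

Take a variable $e$ for the constant $1$, and one variable for each input and each intermediate value. Record a sum as $u+v=w$, a product $w=uv$ as $we=uv$, and the equality of the two outputs $w_\pm$ as $w_+e=w_-e$. Finally, add the equation $ve=ve$ for each variable $v$, to make the system connected. The solutions with $U(e)=1$ project exactly onto $S$.
\end{proof}

To a connected system $\Sigma$ we associate the following graph of spaces $K(\Sigma)$.
\begin{itemize}
\item For each variable $v$ take an oriented circle $C_v$.
\item For each equation $u+v=w$ take a torus with basis $p,q$. Join the loops $p$, $q$, $pq$, $pq^{-1}$ by four cylinders to $C_u$, $C_v$, $C_w$, $C_w$, respectively.
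\item For each equation $v_1v_4=v_2v_3$ take a copy of $\cM$. Join the loops $x_1$, $x_2$, $y_1$, $y_2$ by four cylinders to $C_{v_1}$, $C_{v_2}$, $C_{v_3}$, $C_{v_4}$, respectively.
\end{itemize}
This is a finite connected aspherical $2$-complex. Let $g_v\in\pi_1(K(\Sigma))$ be an element represented by $C_v$. It has infinite order.

\begin{prop}\label{prop:system}
Let $\Sigma$ be a connected system and let $U\colon V\to\Rp$. The following are equivalent:
\begin{itemize}
\item[(a)] $U$ is a solution of $\Sigma$;
\item[(b)] $K(\Sigma)$ has a non-positively curved piecewise Euclidean metric in which each $C_v$ is a closed local geodesic of length $\sqrt{U(v)}$;
\item[(c)] $\pi_1(K(\Sigma))$ has a geometric CAT(0) action with $\ell(g_v)^2=U(v)$ for all $v\in V$.
\end{itemize}
\end{prop}

\begin{proof}
Assume (a). Give $C_v$ length $\sqrt{U(v)}$. Make the torus of an equation $u+v=w$ rectangular, with sides $\sqrt{U(u)}$ and $\sqrt{U(v)}$. Then both diagonals have length $\sqrt{U(w)}$. Give each copy of $\cM$ the metric of Lemma \ref{lem:metric}, with $a,b,c,d$ the square roots of $U(v_1),\dots,U(v_4)$. The two ends of every cylinder have the same length, so (b) follows from Lemma \ref{lem:glue}.

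Clearly (b) implies (c).

Assume (c). By the Flat Torus Theorem \cite[II.7.1]{BH}, the restriction of $\ell$ to a subgroup $\gen{p,q}\cong\Z^2$ comes from a Euclidean norm. So
$$\ell(pq)^2+\ell(pq^{-1})^2=2\ell(p)^2+2\ell(q)^2,$$
and the additive equations hold. Each copy of $M$ is a multiplier by Lemma \ref{lem:is-mult}, so the multiplicative equations hold by Proposition \ref{prop:mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Take the system given by Lemma \ref{lem:encode}, and add new variables $w_1,\dots,w_n$ with the equations $w_ie=u_iu_i$. Call the result $\Sigma$. For every solution we have $\sqrt{U(w_i)/U(e)}=U(u_i)/U(e)$. By Proposition \ref{prop:system}, the complex $K=K(\Sigma)$ and the elements $g_0=g_e$, $g_i=g_{w_i}$ have the required properties.
\end{proof}

\subsection{Finite groups of outer automorphisms}

\begin{proof}[Proof of Theorem \ref{thm:fam}]
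Let $Q$ act on $\Rp^Q$ by $(q\cdot\phi)(p)=\phi(q^{-1}p)$, and put
$$S=\{\phi\in\Rp^Q\mid \mathrm{Stab}_Q(\phi)\in\cF\}.$$
This set is defined by equalities and inequalities between coordinates. It is invariant under $Q$ and under rescaling. By Lemma \ref{lem:encode} there is a connected system $\Sigma_0$, with distinct variables $u_p$ ($p\in Q$) among others, such that a function $p\mapsto U(u_p)$ extends to a solution if and only if it belongs to $S$.

Take one copy $\Sigma_q$ of $\Sigma_0$ for each $q\in Q$. In $\Sigma_q$ rename $u_p$ as $u_{qp}$, and keep the other variables of different copies distinct. The union $\Sigma$ of these systems is connected. Left multiplication gives a free action of $Q$ on its variables and on its equations, and hence a free action on $K(\Sigma)$. Let $K=K(\Sigma)/Q$, and let $\pi\colon\pi_1(K)\to Q$ be the epimorphism associated with this regular covering.

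For $P\leqslant Q$, the group $\pi^{-1}(P)$ is the fundamental group of $K(\Sigma)/P=K(\Sigma/P)$. Here $\Sigma/P$ is the system whose variables and equations are the $P$-orbits of those of $\Sigma$. Its solutions are the $P$-invariant solutions of $\Sigma$. By Proposition \ref{prop:system}, $\pi^{-1}(P)$ is CAT(0) if and only if such a solution exists.

If $U$ is a $P$-invariant solution, then the function $p\mapsto U(u_p)$ lies in $S$ and is fixed by $P$. Since $\cF$ is closed under subgroups, $P\in\cF$.

Conversely, let $P\in\cF$. Choose $\phi\in\Rp^Q$ whose level sets are the cosets $Pq$. Its stabilizer is $P$, so $\phi\in S$. For each $q\in Q$, the function $p\mapsto\phi(qp)$ lies in $S$ and depends only on $Pq$. Extend it to a solution of $\Sigma_0$, making the same choice for all elements of $Pq$, and use this solution in $\Sigma_q$. Together these form a $P$-invariant solution of $\Sigma$.
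\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Nielsen}]
In the previous proof let $\cF$ consist of the trivial subgroup, and put $H=\pi_1(K(\Sigma))$. This group is torsion-free and CAT(0). The deck transformations give a homomorphism $Q\to Out(H)$, and $q\in Q$ sends the conjugacy class of $g_{u_p}$ to that of $g_{u_{qp}}$. For any geometric CAT(0) action of $H$, the function $p\mapsto\ell(g_{u_p})^2$ lies in $S$ by Proposition \ref{prop:system}, so its stabilizer is trivial. Thus no $q\ne1$ preserves $\ell$. Inner automorphisms do preserve $\ell$, so $Q\to Out(H)$ is injective.
\end{proof}

\section{Non-positively curved covers of closed manifolds}\label{sec:man}

It remains to prove Theorem \ref{thm:man}. We need a relative hyperbolization that does not depend on a metric, so we recall the construction and verify the properties that we use.

Let $N$ be a finite simplicial complex and let $K\subseteq N$ be a full subcomplex. For every subcomplex $L\subseteq N$ define compact spaces $h_k(L)\subseteq h_k(N)$ by induction. Put $h_0(L)=(L\cap K)\cup L^{(0)}$, and for $k\ge1$ put
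$$h_k(L)=\big(h_{k-1}(L)\times\{-1,1\}\big)\ \cup\ \bigcup_\tau\ h_{k-1}(\partial\tau)\times[-1,1].$$
Here $\tau$ runs over the $k$-simplices of $L$ that are not in $K$. The tubes are attached by the inclusions $h_{k-1}(\partial\tau)\subseteq h_{k-1}(L)$, and are disjoint away from their ends.

There are maps $f_k\colon h_k(N)\to N$ with $f_k(h_k(L))\subseteq L$. The map $f_0$ is the inclusion. The map $f_k$ equals $f_{k-1}$ on both copies of $h_{k-1}(N)$, and on the tube of $\tau$ it is given by $(q,t)\mapsto(1-|t|)b_\tau+|t|f_{k-1}(q)$, where $b_\tau$ is the barycenter of $\tau$.

\begin{lem}\label{lem:manifold}
If $N$ is a closed $n$-manifold then so is $h_n(N)$.
\end{lem}

\begin{proof}
Put $N_k=K\cup N^{(k)}$. We prove by induction that every point of $h_k(N)$ has an open neighborhood $O$ and a homeomorphism $\psi$ from $O$ onto an open subset of $N_k$ such that $\psi(O\cap h_k(L))=\psi(O)\cap L$ for all subcomplexes $L$. The case $k=n$ gives the lemma, and the case $k=0$ is trivial.

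Let $\tau\not\subseteq K$ be a $k$-simplex. By induction $h_{k-1}(\partial\tau)$ is locally homeomorphic to the sphere $\partial\tau$. So the open tube of $\tau$ is a $k$-manifold, and we may map a neighborhood of any of its points onto an open subset of the interior of $\tau$.

For a point in $h_{k-1}(N)\times\{1\}$, take a chart $\psi'\colon O'\to N_{k-1}$ given by induction. Let $O$ be the union of $O'\times\{1\}$ and the sets $(O'\cap h_{k-1}(\partial\tau))\times(0,1]$. Extend $\psi'$ over the latter by $\psi(q,t)=(1-t)b_\tau+t\psi'(q)$. This is a chart of the required kind. Points of the other copy are treated in the same way.
\end{proof}

\begin{lem}\label{lem:npc}
Suppose that $K$ is $2$-dimensional and has a non-positively curved metric in which all simplices are Euclidean. Give the tubes the product metrics. Then $h_k(N)$ is non-positively curved, and $h_k(L)$ is locally convex in it whenever $L\cap K$ is empty or is a single simplex.
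\end{lem}

\begin{proof}
For $k=0$ we must check that a simplex is locally convex in $K$. The links of $K$ are graphs without cycles shorter than $2\pi$. At a boundary point of the simplex, its link is a point or an arc of length at most $\pi$, so this arc admits no shortcut. This gives local convexity.

Let $k\ge1$. Since $K$ is full, $\partial\tau\cap K$ is empty or a simplex for every $\tau\not\subseteq K$. So by induction the tubes are attached along locally convex subspaces, and Lemma \ref{lem:glue} applies.

Local convexity of $h_k(L)$ is clear at points of open tubes. Near any other point, $h_k(N)$ is obtained from a CAT(0) ball $B\subseteq h_{k-1}(N)$ by gluing the products $Y_\tau\times[0,\e)$ along the convex sets $Y_\tau=B\cap h_{k-1}(\partial\tau)$. The subspace $h_k(L)$ consists of the convex set $Y=B\cap h_{k-1}(L)$ and the products with $\tau\subseteq L$, for which $Y_\tau\subseteq Y$. A geodesic between two points of this subspace either stays in one product, or consists of a segment in $B$ with endpoints in $Y$ and at most two segments in the products containing its ends. In both cases it stays in the subspace.
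\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:man}]
Let $K$, $\wt K$ and $G$ be as in the proof of Theorem \ref{thm:ext}. The complex $K$ is glued from rectangles by piecewise affine maps, and the metric on $\wt K$ is Euclidean on each rectangle. So any triangulation of $K$ that is linear on the rectangles lifts to a triangulation of $\wt K$ by Euclidean simplices.

A general position linear map from such a triangulation to $\R^n$ is an embedding if $n\ge5$. If $n=4$ it is an immersion whose only singularities are finitely many transverse double points inside triangles. Take a regular neighborhood of the image, pulled back along the immersion if $n=4$ (see \cite{RS}). This is a compact PL $n$-manifold that retracts onto $K$. Its double $N$ is a closed PL manifold that retracts onto $K$. Triangulate $N$ so that $K$, linearly subdivided, is a full subcomplex. The retraction shows that $G$ injects into $\pi_1(N)$, and that $\wt K\to K$ extends to a double cover $\wt N\to N$.

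Apply the construction above to $(N,K)$ and to $(\wt N,\wt K)$. Every simplex of $N$ lifts to $\wt N$, so by induction $h_k(\wt N)\to h_k(N)$ is a double cover; it is the pull-back of $\wt N$ along $f_k$. Let $X_0=K$, and let $X_k$ be the component of $h_k(N)$ containing $X_{k-1}\times\{1\}$. By Lemma \ref{lem:manifold}, $X_n$ is a closed $n$-manifold. By Lemma \ref{lem:npc} it has a non-positively curved piecewise Euclidean double cover, which is connected because it contains $\wt K$. In particular, $X_n$ is aspherical.

The space $X_k$ is a graph of spaces with $X_{k-1}$ as a vertex space. Its edge spaces are components of the spaces $h_{k-1}(\partial\tau)$. They lift to locally convex subspaces of $h_{k-1}(\wt N)$, so the attaching maps are $\pi_1$-injective. Since $f_k$ maps each tube into a simplex, all edge groups lie in the kernel of $\pi_1(X_k)\to\pi_1(N)$. This homomorphism is injective on $G$. So no non-trivial subgroup $W\leqslant G$ is conjugate into an edge group.

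By Lemma \ref{lem:centr-tree} and induction on $k$, the centralizer of every such $W$ in $\pi_1(X_n)$ is contained in $G$. Hence $M$ is a multiplier in $\pi_1(X_n)$. By Remark \ref{rem:overgroup}, this group is not CAT(0).
\end{proof}

\end{document}
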